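\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\def\bx{\bar{x}}
\def\N{\mathcal{N}}
\def\Q{\mathcal{Q}}
\def\G{\mathcal{G}}
\def\J{\mathbf{J}}
\def\K{\mathbf{K}}
\def\im{\mathop{\rm Im}\nolimits}

\title{Soliton resolution for the 3D\\ Schamel-Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We prove that every energy solution of $\partial_tu+\Delta\partial_xu+\partial_x|u|^{3/2}=0$ on $\R^3$ converges to a sum of decoupled ground states outside the cone filled by linear waves. The data are arbitrary in $H^1(\R^3)$, and the convergence holds for all large times. The proof rests on an inequality which fixes the sign of the total energy flux, and on a Liouville theorem for large solutions.

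\section{Introduction and main results}

We study the large time behaviour of the real solutions of
\begin{equation}\label{zk}
u_t+\Delta u_x+(|u|^{3/2})_x=0,\qquad u(0)=u_0,
\end{equation}
where $u=u(t,\bx)$ and $\bx=(x,y)\in\R\times\R^2$.

With a quadratic nonlinearity, this is the model of Zakharov and Kuznetsov \cite{ZK} for ion-acoustic waves in a magnetized plasma. When trapped electrons are taken into account, the square is replaced by Schamel's power $3/2$, see \cite{Sc,MuP}. The derivation concerns $u\ge0$, and we extend the nonlinearity as an even function. The mass and the energy are
$$
M(u)=\int u^2,\qquad E(u)=\int\Big(\frac12|\nabla u|^2-\frac25|u|^{3/2}u\Big).
$$
Let $e_1=(1,0,0)$. The equation has the solitons $Q_c(\bx-cte_1)$, $c>0$, where $Q_c=c^2Q(\sqrt c\,\cdot)$ and $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^{3/2}$.

For the quadratic equation on $\R^3$, the first goal was a global theory in the energy space. Local well-posedness in $H^s$ was proved by Linares and Saut \cite{LS} for $s>9/8$, and by Ribaud and Vento \cite{RV} for $s>1$. Molinet and Pilod \cite{MP} showed that these solutions are global. Herr and Kinoshita \cite{HK} reached $s>-1/2$, which gives global solutions in $L^2$ and in $H^1$. The next question is what global solutions look like. The soliton resolution conjecture predicts that they split into solitons and radiation.

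For equations of Zakharov-Kuznetsov type, solutions have been described mostly in perturbative regimes. Subcritical solitons are orbitally stable \cite{dB}. In the quadratic case they are asymptotically stable in dimensions two \cite{CMPS} and three \cite{FHRY}, and scattering solutions are constructed in \cite{Se}. For large data, decay along a sequence of times is known in some regions free of solitons \cite{MMPP}. Resolution of large solutions has been proved for integrable models, see for instance \cite{GGM}. It has also been proved for bounded solutions of the energy-critical wave equation, either in the radial case \cite{DKM,JL} or along a sequence of times \cite{DJKM}. Here we obtain it for \eqref{zk}, outside the radiation cone, with no symmetry and for all times.

Call a vector $\nu=(1,a)\in\R\times\R^2$ \emph{admissible} if $|a|<\sqrt3$. A \emph{bounded solution} is a distributional solution in $L^\infty_tH^1\cap C_tL^2$. An \emph{energy solution} is a bounded solution on $[0,\infty)$ with Kato's smoothing property \cite{Ka}: for all admissible $\nu$ and all $T>0$,
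\begin{equation}\label{kato}
\int_0^T\!\!\int_{|\nu\cdot\bx-X|\le1}|\nabla^2u|^2\quad\text{is bounded in $X\in\R$ and tends to $0$ as $X\to+\infty$.}
\end{equation}
Uniqueness in this class is neither claimed nor used.

\begin{theorem}\label{th-res}
Every $u_0\in H^1(\R^3)$ gives rise to an energy solution of \eqref{zk}. For every energy solution $u$ there are an empty, finite or infinite sequence $c_1\ge c_2\ge\dots>0$ and $C^1$ curves $z_j(t)$ with the following properties. As $t\to+\infty$,
$$
z_j'(t)\to c_je_1,\qquad |z_i(t)-z_j(t)|\to\infty\quad(i\ne j),
$$
and for all $\beta>0$ and $0\le\theta<\sqrt3$,
\begin{equation}\label{res}
\Big\|u(t)-\sum_{c_j\ge\beta}Q_{c_j}(\cdot-z_j(t))\Big\|_{H^1(x+\theta|y|>\beta t)}\to0.
\end{equation}
Moreover $\sum_jM(Q_{c_j})\le M(u_0)$ and $\sum_jE(Q_{c_j})\le E(u_0)$. In particular, at least one soliton appears if $E(u_0)<0$.
\end{theorem}

The group velocities of linear waves fill the cone $x+\sqrt3|y|\le0$, so \eqref{res} covers every velocity outside this cone. The solitons are identified by the following result.

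\begin{theorem}\label{th-liou}
Let $v\neq0$ be a bounded solution on $\R$. Let $V=(V_1,V_\perp)$ satisfy $V_1+\sqrt3|V_\perp|>0$, and assume that
\begin{equation}\label{conc}
\forall\eps>0,\qquad\lim_{|t|\to\infty}\int_{|\bx-Vt|>\eps|t|}v^2(t)=0.
\end{equation}
Then $V=ce_1$ with $c>0$, and $v=Q_c(\bx-cte_1-z)$ for some $z\in\R^3$.
\end{theorem}

Condition \eqref{conc} is weaker than compactness, since it allows several bumps to separate at a sublinear rate. This is what lets us treat solitons of equal speeds. To deal with structures whose velocity lies in the radiation cone, we prove that
\begin{equation}\label{ineq}
\Q(u):=\int\Big((\Delta u+|u|^{3/2})u_{xx}+\frac12(\Delta u+|u|^{3/2})^2\Big)\ge\frac1{400}\int|u|^3
\end{equation}
for all $u\in H^2(\R^3)$. The total flux of energy in the direction $e_1$ is $-\Q(u)$, so these structures have positive energy. An ergodic argument then shows that a combination of the energy and the mass lying to the right of a moving plane is almost decreasing, whatever the size of the solution.

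Several ideas come from earlier work. Combining monotonicity with a Liouville theorem is the strategy of Martel and Merle \cite{MM}, and oblique planes were used in \cite{CMPS}. Tao \cite{Ta} compared the motions of mass and energy for generalized KdV equations. The proof of \eqref{ineq} adapts the vector fields of Gidas and Spruck \cite{GS} to functions which change sign. The proof of Theorem \ref{th-liou} follows the scheme used to exclude embedded eigenvalues: superexponential decay as in \cite{FH}, obtained by continuation along complex Fermi surfaces as in \cite{KV}.

We do not obtain the result for the quadratic equation, for which test functions suggest that the analogue of \eqref{ineq} is false. The odd nonlinearity $|u|^{1/2}u$ is not covered either, and we prove no decay inside the radiation cone.

Section \ref{sec-not} fixes the notation. Section \ref{sec-flux} contains the local conservation laws and the proof of \eqref{ineq}. Theorem \ref{th-liou} is proved in Section \ref{sec-liou}, the monotonicity estimates in Section \ref{sec-mon}, and Theorem \ref{th-res} in Section \ref{sec-th}.

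\section{Notation}\label{sec-not}

We write $A\lesssim B$ for $A\le CB$. Constants may depend on $\nu$ and on $\sup_t\|u(t)\|_{H^1}$. We set $f(u)=|u|^{3/2}$, $\kappa=5/14$ and
$$
h_\sigma(u)=\frac12|\nabla u|^2-\frac25uf(u)+\kappa\sigma u^2 .
$$
Scaling and the relation $\partial_cE(Q_c)=-\frac c2\partial_cM(Q_c)$ give
\begin{equation}\label{poho}
M(Q_c)=c^{5/2}M(Q),\qquad E(Q_c)=-\kappa cM(Q_c).
\end{equation}

Let $\varphi(r)=e^r/(1+e^r)$, so that $|\varphi''|,|\varphi'''|\le\varphi'\le e^{-|r|}$. Given an admissible $\nu$ and $R\ge1$, we define
$$
M^R(t,X)=\int\varphi\Big(\frac{\nu\cdot\bx-X}R\Big)u^2(t),\qquad
H^R_\sigma(t,X)=\int\varphi\Big(\frac{\nu\cdot\bx-X}R\Big)h_\sigma(u(t)).
$$
Admissibility means that the form $q_\nu(p)=|p|^2+2p_1\,\nu\cdot p$ is positive definite on $\R^3$. We also use the densities
$$
\N=u^2+|\nabla u|^2+|\nabla^2u|^2,\qquad
\mathcal C=|u|^{5/2}+|u|^3+|u|^{1/2}|\nabla u|^2+|u|^{3/2}|\nabla^2u|.
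$$
On a unit cube $I$, the H\"older and Sobolev inequalities yield
\begin{equation}\label{cube}
\int_I\mathcal C\lesssim\|u\|_{L^2(I)}^{1/2}\|u\|_{H^1(I)}\|u\|_{H^2(I)},\qquad
\int_I|u|^{5/2}\lesssim\|u\|_{L^2(I)}^{3/2}\|u\|_{H^1(I)}.
\end{equation}
A set is \emph{$\delta$-clean} at time $t$ if $\int_{B(z,2)}u^2(t)\le\delta$ for each of its points $z$.

A function of $t$ is \emph{tempered} if it is $O(e^{\eps|t|})$ for every $\eps>0$. The Fourier-Laplace transform is $\hat g(\zeta)=\int e^{-i\zeta\cdot\bx}g\,d\bx$, where $\zeta=(\xi,\eta_1,\eta_2)\in\C^3$. The \emph{tube} over $O\subset\R^3$ is $\{\im\zeta\in O\}$.

\section{Flux estimates}\label{sec-flux}

\subsection{Local conservation laws}

Introduce the fluxes
\begin{align*}
\J&=-2u_x\nabla u-\Big(|\nabla u|^2-\frac65uf\Big)e_1,\\
\K&=-\sum_i\partial_iu_x\nabla\partial_iu+f'(u)u_x\nabla u-\Big(\frac12|\nabla^2u|^2+f\Delta u+\frac12f^2\Big)e_1 .
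\end{align*}
Note that $\int K_1=-\Q(u)$ for $u\in H^2$. We have
\begin{align}
\frac d{dt}\int\phi\,u^2&=\int\nabla\phi\cdot\J+\int\Delta\phi_x\,u^2,\label{locM}\\
\frac d{dt}\int\phi\,h_0&=\int\nabla\phi\cdot\K+\frac12\int\Delta\phi_x|\nabla u|^2.\label{locE}
\end{align}
Mollification in space justifies \eqref{locM} for bounded solutions and $\phi\in C^3_b$. It justifies \eqref{locE} for $\phi\in C_c^\infty$ if in addition $\nabla^2u\in L^2_{loc}$ in space-time, because then $\nabla f(u)\in L^2_{loc}$.

For energy solutions, \eqref{locE} also holds with $\phi=\varphi((\nu\cdot\bx-X)/R)$. Indeed, a cutoff at $|\bx|\sim L$ produces an error $O(L^{-1}\iint_{|\bx|\sim L}\phi\N)$. For small $\eps$, the set $\{|\bx|\ge L,\ \nu\cdot\bx\ge-\eps|\bx|\}$ is covered by finitely many half-spaces $\nu'\cdot\bx\ge\eps L$ with $\nu'$ admissible. On the rest of $\{|\bx|\ge L\}$, $\phi$ is exponentially small. Hence the error tends to zero by \eqref{kato}.

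Let $X(t)$ be Lipschitz and $\chi=R^{-1}\varphi'((\nu\cdot\bx-X(t))/R)$. We get
\begin{equation}\label{dH}
\frac d{dt}H^R_\sigma(t,X(t))=-\int\chi\big(D_{\sigma,X'}+O(R^{-2}\N)\big),\qquad
D_{\sigma,s}=sh_\sigma-\nu\cdot(\K+\kappa\sigma\J).
\end{equation}
Here $D_{\sigma,s}$ is the sum of a term $O(\mathcal C)$ and of the positive definite form
\begin{equation}\label{quad}
\frac12\sum_iq_\nu(\nabla\partial_iu)+\kappa\sigma q_\nu(\nabla u)+\frac s2|\nabla u|^2+\kappa s\sigma u^2 .
\end{equation}

\begin{lemma}\label{lem-clean}
Let $\Lambda\subset(0,\infty)$ be compact. There is $\delta=\delta(\Lambda)>0$ such that the following holds for large $R$. Suppose that $\sigma,X'(t)\in\Lambda$, that $d(t)\ge0$, and that the slab $|\nu\cdot\bx-X(t)|<d(t)$ is $\delta$-clean. Then energy solutions satisfy
\begin{equation}\label{clean}
\frac d{dt}H^R_\sigma(t,X(t))\le-c\int\chi\N+\frac CRe^{-d(t)/R},
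\end{equation}
and bounded solutions satisfy $\frac d{dt}M^R(t,X(t))\le CR^{-1}e^{-d(t)/R}$.
\end{lemma}

\begin{proof}
The weight $\chi$ is comparable to a constant on each unit cube. On the cubes which meet the slab, \eqref{cube} lets us absorb $\mathcal C$ into \eqref{quad}. On the others we use $\int_I\mathcal C\le\eps\int_I\N+C_\eps\|u\|^2_{H^1(I)}$ and $\chi\lesssim R^{-1}e^{-d/R}$. The mass is treated in the same way.
\end{proof}

We also take $\delta(\Lambda)$ so small that, by \eqref{cube}, the quadratic part of $h_\sigma$ dominates $|u|^{5/2}$ on the cubes meeting a $\delta$-clean set. Choosing $d=0$ in \eqref{clean} shows that
\begin{equation}\label{smooth}
\sup_{t\ge0,\ X\in\R}\int_t^{t+1}\!\!\int_{|\nu\cdot\bx-X|\le1}\N<\infty.
\end{equation}

\begin{proposition}\label{prop-ex}
For every $u_0\in H^1$ there is an energy solution.
\end{proposition}

\begin{proof}
Put $\eps\Delta u$ on the right-hand side of \eqref{zk}. The map $f$ is locally Lipschitz from $H^{1/2}$ to $L^2$, and
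\begin{equation}\label{f34}
\|f(u)\|_{H^{3/4}}\lesssim\|f(u)\|_{W^{1,12/7}}\lesssim\|u\|_{H^1}^{3/2}.
\end{equation}
The usual parabolic contraction argument therefore gives a local solution in $C_tH^1\cap L^2_tH^2$. Its mass decreases, and
$$
E'=-\eps\int(\Delta u+f)\Delta u\le\frac\eps4\int|u|^3 .
$$
By the Gagliardo-Nirenberg inequality, it exists on $[0,\eps^{-1/2}]$ with an $H^1$ bound independent of small $\eps$.

Fix $\sigma$ and $R$ large. By \eqref{cube}, $H^R_\sigma$ is comparable to $\int\varphi\,(u^2+|\nabla u|^2)$. The viscosity adds at most $C\eps$ to \eqref{dH}. The proof of Lemma \ref{lem-clean} thus gives
$$
\frac d{dt}H^R_\sigma(t,X+t)+c\int\chi\N\le CH^R_\sigma(t,X+t)+C\eps .
$$
So $\int_0^T\!\int\chi\N\le C_T(H^R_\sigma(0,X)+\eps)$. A subsequence converges in $C_tL^2_{loc}$ to a solution which satisfies \eqref{kato}. It conserves the mass by mollification, so it is continuous in $L^2$.
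\end{proof}

\subsection{The sign of the energy flux}

\begin{proposition}\label{prop-ineq}
Inequality \eqref{ineq} holds for all real $u\in H^2(\R^3)$.
\end{proposition}

We first need a substitute for $|\nabla u|^2/u$. For $\gamma>0$, $u\in\R$ and a vector $P$, set
$$
\Pi_\gamma(u,P)=\inf_{q>\max(0,-u)}\Big(\frac{|P|^2}{u+q}+\gamma q^{3/2}\Big).
$$
This function is convex, hence locally Lipschitz. The optimal $q\ge\max(0,-u)$ solves $|P|^2=\frac32\gamma q^{1/2}(u+q)^2$. Let $b$ be a vector with $P=(u+q)b$ and $|b|^2=\frac32\gamma q^{1/2}$. Then
\begin{equation}\label{ar}
\Pi_\gamma=a+r,\qquad a=b\cdot P=\frac32\gamma q^{1/2}(u+q),\qquad r=\gamma q^{3/2}.
\end{equation}
If $u$ and $P$ are smooth functions of $\bx$, then almost everywhere
\begin{equation}\label{chain}
\partial\,\Pi_\gamma(u,P)=-|b|^2\partial u+2b\cdot\partial P .
\end{equation}
On the set $P=0$ this follows from $\Pi_\gamma(u,0)=\gamma\max(0,-u)^{3/2}$ and $\partial P=0$ a.e.

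We use the index $1$ for $P=u_x$ and $\gamma_1=2$, and the index $2$ for $P=\nabla_yu$ and $\gamma_2=15/4$. In this subsection we abbreviate $X=u_{xx}$, $T=\Delta_yu$ and $S=\nabla_yu_x$.

\begin{lemma}\label{lem-null}
For $u\in C_c^\infty(\R^3)$,
\begin{gather}
\int(3a_1+r_1)X=\int a_1^2,\label{n1}\\
\int\Big(\frac2{15}T^2+0.2\,(2a_2+r_2)T\Big)\ge\frac18\int a_2^2,\label{n2}\\
\int\Big(1.2|S|^2+0.6(a_1+r_1)T+0.4(a_2+r_2)X\Big)\ge\frac{0.496}3\int a_1a_2.\label{n3}
\end{gather}
\end{lemma}

\begin{proof}
Integrating $\partial_x(u_x(a_1+r_1))$ and using \eqref{chain} gives \eqref{n1}.

Integrating ${\rm div}_y((a_2+r_2)\nabla_yu)$ gives $\int(2a_2+r_2)T=\int(a_2^2-2a_2Y)$. Here $Y=n\cdot(\nabla_y^2u)n-T/2$, and $n$ is a unit vector parallel to $\nabla_yu$. Since
$$
\int Y^2\le\int\Big(\frac14(u_{y_1y_1}-u_{y_2y_2})^2+u_{y_1y_2}^2\Big)=\frac14\int T^2,
$$
we get \eqref{n2} by completing the square in $Y$.

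Finally let $Z_1=b_1\nabla_yu$ and $Z_2=u_xb_2$, so that $Z_1\cdot Z_2=|Z_1||Z_2|=a_1a_2$. Integration by parts gives
$$
\int(a_1+r_1)T=\int(|Z_1|^2-2Z_1\cdot S),\qquad\int(a_2+r_2)X=\int(|Z_2|^2-2Z_2\cdot S).
$$
Minimizing in $S$, we bound the left-hand side of \eqref{n3} from below by the integral of
$$
0.3|Z_1|^2+\frac4{15}|Z_2|^2-0.4\,Z_1\cdot Z_2\ge(2\sqrt{0.08}-0.4)\,a_1a_2 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ineq}]
By density we may take $u\in C_c^\infty$. As $\int XT=\int|S|^2$,
$$
2\Q=\int\Big(3X^2+2.8XT+\frac{13}{15}T^2+1.2|S|^2+\frac2{15}T^2+2f(2X+T)+f^2\Big).
$$
Define
$$
(\alpha_1,\alpha_2)=(1.68,\tfrac{334}{375})\ \text{ where }u\ge0,\qquad(\alpha_1,\alpha_2)=(1.43,\,0.975)\ \text{ where }u<0,
$$
and put $g_1=3(2-\alpha_1)$, $g_2=3(1-\alpha_2)$. Each $g_if$ is a $C^1$ function of $u$, so
$$
\int f(2X+T)=\int f(\alpha_1X+\alpha_2T)-\frac13\int f'(u)\big(g_1|P_1|^2+g_2|P_2|^2\big).
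$$
Insert this identity, \eqref{n2}, \eqref{n3}, and $0.68$ times \eqref{n1}. The second derivatives then occur only in $3X^2+2.8XT+\frac{13}{15}T^2+2L_1X+2L_2T$, where
\begin{align*}
L_1&=\alpha_1f-0.34(3a_1+r_1)-0.2(a_2+r_2),\\
L_2&=\alpha_2f-0.3(a_1+r_1)-0.1(2a_2+r_2).
\end{align*}
The minimum of this expression over $(X,T)$ is $-\frac13|(L_1,\frac{15L_2-7L_1}4)|^2$. Therefore $6\Q\ge\int\mathcal I$, with
\begin{align*}
\mathcal I={}&3f^2-\Big|fA-\sum_i(a_iB_i+r_iC_i)\Big|^2+2.04a_1^2+0.375a_2^2+0.496a_1a_2\\
&-2f'(u)\sum_ig_i|P_i|^2 .
\end{align*}
Here $A=(\alpha_1,\frac{15\alpha_2-7\alpha_1}4)$ and
$$
B_1=(1.02,-0.66),\quad C_1=(0.34,0.53),\quad B_2=(0.2,0.4),\quad C_2=(0.2,0.025).
$$
We claim that $\mathcal I\ge0.0176f^2+\mathcal B$ at every point, where
$$
\mathcal B=(2.04+\ell_1)a_1^2+(0.375+\ell_2)a_2^2+0.496a_1a_2-\Big|\sum_ia_i(B_i+\theta_iC_i)\Big|^2
$$
and $\theta_i$, $\ell_i$ are defined below.

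\begin{itemize}
\item The case $u\ge0$.\\
We have $A=(1.68,0.4)$, $3-|A|^2=0.0176$ and $(g_1,g_2)=(0.96,0.328)$. Moreover
$$
A\cdot B_1=1.4496,\quad A\cdot C_1=0.7832,\quad A\cdot B_2=0.496,\quad A\cdot C_2=0.346,
$$
so that $A\cdot B_i\ge\frac32g_i$ and $A\cdot C_i\ge\frac34g_i$. We drop the index $i$. If $P=0$ then $a=r=0$. Otherwise let $t=q/(u+q)\in(0,1]$, so that $r=\theta a$ with $\theta=\frac23t$. By \eqref{ar},
\begin{align*}
2fA\cdot(aB+rC)-2gf'(u)|P|^2&\ge ga\,u^{1/2}(u+q)\big[(1-t)(3+t)-3\big]\\
&=-\frac{2g}\gamma a^2\sqrt{t(1-t)}\,\frac{2+t}3 .
\end{align*}
Now $\sqrt{t(1-t)}\le(9-5t)/12$ and $(9-5t)(2+t)\le21-8.7t$. The claim holds with
$$
\ell_i=-\frac{2g_i}{\gamma_i}\cdot\frac{21-8.7t_i}{36},\qquad\theta_i=\frac23t_i\in[0,\tfrac23].
$$

\item The case $u<0$.\\
We have $A=\gamma_1C_1+\gamma_2C_2$, $2g_1/\gamma_1=1.71$ and $2g_2/\gamma_2=0.04$. Let $s=\sqrt{|u|/q}\in(0,1]$. By \eqref{ar},
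$$
r-\gamma f=\theta a,\qquad\theta=\frac23\Big(1+\frac{s^2}{1+s}\Big),\qquad-f'(u)|P|^2=\frac{sa^2}\gamma .
$$
Since $s\ge3\theta-2$, the claim holds with
$$
\ell_i=\frac{2g_i}{\gamma_i}(3\theta_i-2),\qquad\theta_i\in[\tfrac23,1].
$$
\end{itemize}

In each case $\mathcal B$ is a concave function of $(\theta_1,\theta_2)$ on a square, so it suffices to check its sign at the corners. Write $\mathcal B=p_{11}a_1^2+2p_{12}a_1a_2+p_{22}a_2^2$. The table gives lower bounds for the coefficients.
\begin{center}
\begin{tabular}{c|ccc||c|ccc}
$u\ge0$&$p_{11}$&$p_{22}$&$p_{12}$&$u<0$&$p_{11}$&$p_{22}$&$p_{12}$\\\hline
$(0,0)$&$0.004$&$0.072$&$0.308$&$(2/3,2/3)$&$0.391$&$0.090$&$-0.040$\\
$(0,2/3)$&$0.004$&$0.030$&$0.183$&$(2/3,1)$&$0.391$&$0.074$&$-0.121$\\
$(2/3,0)$&$0.063$&$0.072$&$0.121$&$(1,2/3)$&$1.883$&$0.090$&$-0.152$\\
$(2/3,2/3)$&$0.063$&$0.030$&$-0.040$&$(1,1)$&$1.883$&$0.074$&$-0.241$
\end{tabular}
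\end{center}
In all eight cases $p_{12}\ge-\sqrt{p_{11}p_{22}}$. As $a_1,a_2\ge0$, we get $\mathcal B\ge0$, and $6\Q\ge0.0176\int|u|^3$.
\end{proof}

\section{Proof of Theorem \ref{th-liou}}\label{sec-liou}

Let $v$ be as in Theorem \ref{th-liou}, and $w(t,\bx)=v(t,\bx+Vt)$. For $k=(\lambda,\mu)\in\R\times\R^2$ we set
$$
F(t,k)=\int e^{k\cdot\bx}f(w(t))>0 .
$$

\begin{lemma}\label{lem-loc}
For some $\delta_0>0$, $\|e^{\delta_0|\bx|}w(t)\|_{L^2\cap L^3}$ is tempered. Moreover $V=ce_1$ with $c>0$.
\end{lemma}

\begin{proof}
The admissible $\nu$ with $s:=\nu\cdot V>0$ form a nonempty open set. Fix one of them, and take $\delta$ and $R$ from Lemma \ref{lem-clean} with $\Lambda=\{s/2\}$. By \eqref{conc}, the region $|\bx-Vt|\ge\eps|t|+C_\eps$ is $\delta$-clean for all $t$. For $t\le t_0$, let $X(t)=st_0+Y+\frac s2(t-t_0)$. We may take
$$
d(t)=\max\Big(0,\ Y+\frac s2(t_0-t)-2\eps|t|-2C_\eps\Big).
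$$
Also $M^R(t,X(t))\to0$ as $t\to-\infty$. Integrating in time, we get for small $\eps$
$$
\int_{\nu\cdot\bx>Y}w^2(t_0)\le C_\eps'e^{(2\eps|t_0|-Y)/R}.
$$
The symmetry $(t,\bx)\mapsto(-t,-\bx)$ gives the same bound for $-\nu$. Three independent choices of $\nu$ yield the $L^2$ bound. Interpolation with $L^6$ yields the $L^3$ bound.

For small $k$, the function $U=\int e^{k\cdot\bx}w$ is tempered and solves $U_t=-\gamma U+\lambda F$, with $\gamma=k\cdot V-\lambda|k|^2$. Hence
$$
U(0,k)=\pm\lambda\int_0^\infty e^{-|\gamma|t}F(\mp t,k)\,dt\qquad\text{if }\pm\gamma>0 .
$$
If $V_\perp\ne0$, then $\gamma$ changes sign at a small $k$ with $\lambda>0$. Since $F>0$, $U(0,\cdot)$ would be discontinuous there, which is absurd. So $V_\perp=0$ and $V_1>0$.
\end{proof}

By scaling we assume from now on that $c=1$. Then
$$
\partial_t\hat w=i\omega\hat w-i\xi\widehat{f(w)},\qquad\omega(\zeta)=\xi b,\qquad b=1+\xi^2+\eta_1^2+\eta_2^2 .
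$$
For a source $g$ we define
\begin{equation}\label{G}
\G g(t,\zeta)=\mp i\xi\int_0^\infty e^{\pm is\omega}\hat g(t\mp s,\zeta)\,ds\qquad\text{if }\pm\im\omega(\zeta)>0 .
\end{equation}
This is the only tempered solution of $\partial_tG=i\omega G-i\xi\hat g$. It is holomorphic off $\Sigma=\{\im\omega=0\}$ in any open tube where $\hat g$ is holomorphic and locally uniformly tempered. A point of $\Sigma$ is \emph{removable} if $\G g(t,\cdot)$ extends holomorphically near it.

\begin{lemma}\label{lem-hartogs}
Let $\tau\in\R$. Consider a path in the domain of $\hat g$ along which $\omega=\tau$ and $\nabla\omega\ne0$. If one point of the path is removable, then all its points are.
\end{lemma}

\begin{proof}
This is Hartogs' argument. Take local coordinates $(\omega,\zeta')\in\C\times\C^2$. Suppose that $(\tau,0)$ is removable and that the chart contains $\{\tau\}\times\{|\zeta'|\le r\}$. Expand $\G g=\sum G_n(\omega,\zeta')$ in homogeneous polynomials in $\zeta'$. The functions $\frac1n\log\sup_{|\zeta'|=1}|G_n|$ are subharmonic and uniformly bounded above near $\omega=\tau$. Their upper limit is at most $-\log r$ off the real axis. By the mean value inequality and Fatou's lemma, they are at most $-\log r+\eps$ near $\tau$ for large $n$. Thus every $(\tau,\zeta')$ with $|\zeta'|<r$ is removable. The removable points therefore form an open and closed subset of the path.
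\end{proof}

Let $\Gamma=\{k:|\mu|<\sqrt3|\lambda|,\ |k|<1\}$. For $k=\lambda\nu\in\Gamma$ and $p\in\R^3$ we have $\im\omega(p+ik)=\lambda(q_\nu(p)+1-|k|^2)$. Suppose that $\|e^{k\cdot\bx}f(w)\|_{L^2}$ is tempered. Then the identity $\hat w=\G f(w)$ can be continued along the segment $(0,k]$, and for $0\le\theta<1$,
\begin{equation}\label{parab}
\|e^{k\cdot\bx}w(t)\|_{H^{m+\theta}}\lesssim\int_\R e^{-c_k|s|}|s|^{-\frac{1+\theta}2}\|e^{k\cdot\bx}f(w(t+s))\|_{H^m}\,ds .
\end{equation}
Take $m=0$ and $\theta=1/2$. The norm on the right is $\|e^{2k\cdot\bx/3}w\|_{L^3}^{3/2}$, and $H^{1/2}\subset L^3$. By iteration, $\|e^{k\cdot\bx}w\|_{L^3}$ is tempered for all $k\in\Gamma$. The convex hull of $\Gamma$ contains the ball $|k|<\sqrt3/2$, and $\frac32\cdot\frac{\sqrt3}2>\frac54$. By H\"older's inequality,
\begin{equation}\label{tubes}
\|e^{k\cdot\bx}w\|_{L^1}\text{ is tempered for }|k|<\tfrac{\sqrt3}2,\qquad F(\cdot,k)\text{ is tempered for }|k|<\tfrac54 .
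\end{equation}

\begin{lemma}\label{lem-pole}
For every $t$, the function $b\,\G f(w)(t,\cdot)$ is holomorphic near $(0,i,0)$. Moreover, for some $\delta_1>0$,
\begin{equation}\label{poly}
|w(t,\bx)|\lesssim(1+|t|)e^{-\delta_1|\bx|}.
\end{equation}
\end{lemma}

\begin{proof}
For the first claim we may take $t=0$. Let $G=\G f(w)(0,\cdot)$. We use the coordinates $(\xi,b,\eta_2)$, with
$$
\eta_1=i\sqrt{1+\xi^2+\eta_2^2-b},\qquad|b|\le2/5,\qquad|\xi|,|\eta_2|<\rho_0 .
$$
For small $\rho_0$ these points satisfy $|\zeta|<5/4$. Those with $b=2/5$ satisfy $|\zeta|<\sqrt3/2$, and $G=\hat w$ near them.

Start from a point of $\Sigma$ with $b\neq0$. Move $b$ along a circle to $|b|$, and then along the real axis to $2/5$, keeping $\xi b$ and $\eta_2$ fixed. Since $|\xi|$ does not increase, Lemma \ref{lem-hartogs} applies. So $G$ is holomorphic for $b\ne0$.

In particular $G$ is bounded at $(\xi,b,\eta_2)=(\pm i/T,-0.3,0)$ as $T\to\infty$. At these points $\zeta=ik$ with $k=(\pm1/T,\mu_1,0)$ and $\mu_1>1.1$, so the integrand in \eqref{G} is positive. We deduce that for large $T$,
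\begin{equation}\label{ces1}
\int_{-T}^TF(s,(0,\mu_1,0))\,ds\lesssim T,\qquad0\le\mu_1\le1.1 .
\end{equation}
Indeed $e^{\pm x/T}\sim1$ for $|x|\le T$, and the region $|x|>T$ contributes $o(1)$ by \eqref{tubes}.

Now let $\xi\neq0$ and $\eta_2$ be real, and $|b|<0.1$. By \eqref{G} and \eqref{ces1}, $|G|\lesssim1/|\im b|$. The mean value inequality for $\log|G|$, on the circle of center $b$ and radius $|b|/2$, gives $|G|\lesssim1/|b|$ for small $b$. So the Laurent coefficients of $G$ in $b$ of order $\le-2$ vanish for real $(\xi,\eta_2)$, hence identically. This proves the first claim.

Next take $\xi=\pm i\rho_0/2$ and $\eta_2=0$, and let $b\to0^\pm$. The integrand in \eqref{G} is again positive, and $|G|\lesssim1/|b|$. This bounds $T^{-1}\int_0^TF(\pm s,k)\,ds$ for $T=1/|b|$ and vectors $k$ close to $(\pm\rho_0/2,\sqrt{1-\rho_0^2/4},0)$, with all four choices of signs. The same holds after a rotation in $y$. Hence, for some $\delta_2>0$,
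$$
A(s):=\int e^{\delta_2|\bx|}f(w(s))\qquad\text{satisfies}\qquad\int_{-T}^TA\lesssim1+T .
$$
Interpolation between \eqref{f34} and $L^1\subset H^{-2}$ gives $\|e^{k\cdot\bx}f(w)\|_{H^{2/3}}\lesssim A^{1/100}$ for $|k|\le\delta_2/100$. We apply \eqref{parab} with $m=2/3$ and $\theta=9/10$, followed by H\"older's inequality in time and the Sobolev embedding. This gives \eqref{poly}.
\end{proof}

Fix $t_*\in\R$, and set
$$
W=w(t+t_*)-w(t),\qquad g=f(w(t+t_*))-f(w(t)),\qquad G=\G g .
$$
We will show that $W=0$. By \eqref{poly}, there is $\rho\in(0,1/20)$ such that
\begin{equation}\label{Wg}
|W|\lesssim(1+|t|)e^{-20\rho|\bx|},\qquad|g|\lesssim(1+|t|)e^{-20\rho|\bx|}|W| .
\end{equation}
We have
$$
G(t)=(e^{it_*\xi b}-1)\,\G f(w)(t)-i\xi\int_t^{t+t_*}e^{i(t+t_*-s)\omega}\widehat{f(w)}(s)\,ds .
$$
By Lemma \ref{lem-pole}, $G(t,\cdot)$ is therefore holomorphic near $(0,i,0)$.

Let $d_1=(1,\sqrt3,0)$ and $d_2=(1,-\sqrt3,0)$. Writing $\zeta=\xi_1d_1+\xi_2d_2+(0,0,\eta_2)$, we have
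$$
\xi=\xi_1+\xi_2,\qquad\omega=p(\xi_1)+p(\xi_2),\qquad p(z)=4z^3+(1+\eta_2^2)z .
$$
Let $S_\lambda=\{\im\xi_1=\lambda,\ \xi_2\in\R,\ \eta_2\in\R\}$. This set corresponds to the weight $e^{\lambda d_1\cdot\bx}$.

\begin{lemma}\label{lem-path}
Suppose that $\hat g$ is holomorphic and tempered in the tube over a neighbourhood of the segment $[0,\lambda_0]d_1$. Then every point of $\Sigma\cap S_\lambda$, $0\le\lambda\le\lambda_0$, is removable for $G$.
\end{lemma}

\begin{proof}
By \eqref{tubes}, $G=\hat W$ over $|k|<\sqrt3/2$, and we may also use paths in the tube over $|k|<5/4$. Take a point of $\Sigma\cap S_\lambda$ with $\xi_1=s+i\lambda$ and $\lambda>0$. Then $4\lambda^2=1+12s^2+\eta_2^2$. Let $\tau$ be the value of $\omega$ there.

Move $(s,\eta_2)$ linearly to $0$, keeping this relation, and let $\xi_2$ be the real solution of $p(\xi_2)=\tau-p(\xi_1)$. Along this path $\lambda$ does not increase and $p'(\xi_2)\ne0$. We reach $\xi_1=i/2$, $\eta_2=0$.

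If $\tau=0$, this is the point $i(\cos\vartheta,\sin\vartheta,0)$ with $\vartheta=\pi/3$. We increase $\vartheta$ towards $\pi/2$. On the way $\omega=0$ and $\nabla\omega=2\xi\zeta\ne0$. We enter the neighbourhood of $(0,i,0)$ where $G$ is holomorphic.

If $\tau\ne0$, let $\xi_1=i\lambda$ with $\lambda$ decreasing from $1/2$ to $0$. The critical values of $p$ are purely imaginary. So we can follow the solution $\xi_2=\alpha-i\beta$ of $p(\xi_2)=\tau-p(i\lambda)$, with $p'(\xi_2)\ne0$ and $\alpha\ne0$. It satisfies
$$
\beta(12\alpha^2+1-4\beta^2)=\lambda-4\lambda^3\in\Big[0,\frac1{3\sqrt3}\Big].
$$
This excludes $|\beta|=1/\sqrt{12}$. By continuity $0\le\beta<1/\sqrt{12}$, and the path ends at a real point. It remains to see that it stays in the tube. We have $|\im\zeta|^2=4(\lambda^2+\lambda\beta+\beta^2)$, and the inequality $\beta-4\beta^3\le\lambda-4\lambda^3$ reads
$$
(\lambda-\beta)(1-|\im\zeta|^2)\ge0 .
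$$
So $|\im\zeta|\le1$ if $\lambda>\beta$. The same is true if $\lambda\le\beta<1/\sqrt{12}$. We conclude by Lemma \ref{lem-hartogs}.
\end{proof}

Holomorphy gives estimates through the following variant of Malgrange's division lemma. For $n\ge1$, put $\|\cdot\|_n=\|(1+|t|)^{-n}\cdot\|_{L^2_t}$.

\begin{lemma}\label{lem-div}
Let $l\in\{1,2\}$, $0<r\le1$ and $A=1+|p'(\xi_l)|$. Suppose that for a.e.\ $t$, $G(t,\cdot)$ is holomorphic near the disc $\{\zeta+zd_l:|z|\le r\}$. Then
$$
\|G(\zeta)\|_n\le C_{n,r}\frac{1+|\xi|}A\int_{|z|\le r}\|\hat g(\zeta+zd_l)\|_n\,d^2z .
$$
If $A\ge100(1+|\xi_l|)$, one can take $C_{n,r}=C_r\exp(C_rn^2/A)$.
\end{lemma}

\begin{proof}
Let $\gamma(z)=|\im\omega(\zeta+zd_l)|$. We have $\int_0^\infty e^{-\gamma s}(1+s)^nds\le\frac2\gamma\max(1,\frac{2n}\gamma)^n$. So \eqref{G} gives
$$
\|G(\zeta+zd_l)\|_n\le m(z)\|\hat g(\zeta+zd_l)\|_n,\qquad m=\frac{2(1+|\xi|)}\gamma\max\Big(1,\frac{2n}\gamma\Big)^n .
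$$
Denote by ${\rm av}$ the average over the disc. Subharmonicity of $\log|G|$ and Jensen's inequality give
$$
|G(t,\zeta)|\le\exp({\rm av}\log m)\ {\rm av}\big(|G(t,\zeta+zd_l)|/m\big).
$$
By Minkowski's inequality, it remains to bound ${\rm av}\log m$. Now
$$
\omega(\zeta+zd_l)=\omega(\zeta)+p'(\xi_l)z+12\xi_lz^2+4z^3 .
$$
Its imaginary part is a real cubic polynomial with a coefficient of size $\gtrsim A$. So the set $\{\gamma\le sA\}$ has area $O(s^{1/3})$, and ${\rm av}\log_+(A/\gamma)\le C_r$. This proves the first bound.

If $A\ge100(1+|\xi_l|)$, then $z\mapsto\omega/p'(\xi_l)$ is uniformly bi-Lipschitz on the disc, and the area is $O(s)$. Hence $n\,{\rm av}\log_+(2n/\gamma)\le C_rn^2/A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-liou}]
For $j\ge0$ set
$$
N_j=\|(1+|t|)^{-j-2}e^{j\rho d_1\cdot\bx}W\|_{L^2(\R^4)} .
$$
On $S_\lambda$ we have $|p'(\xi_1)|+|p'(\xi_2)|\ge12(|\xi_1|^2+\xi_2^2)$. So for the better choice of $l$,
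\begin{equation}\label{bestl}
A\ge1+6(|\xi_1|^2+\xi_2^2),\qquad\frac{1+|\xi|}A\lesssim\frac1{1+|\lambda|}.
\end{equation}

We first show by induction that every $N_j$ is finite. For $j=0$ this follows from \eqref{Wg}. Suppose $N_j<\infty$ and let $n=j+3$. By \eqref{Wg}, $(1+|t|)^{-n}e^{k\cdot\bx}g$ is bounded in $L^2_t(L^1\cap L^2)$ for $k$ within distance $10\rho$ of $[0,j\rho]d_1$. By Lemma \ref{lem-path}, $G(t,\cdot)$ is holomorphic near $S_\lambda$ for $-2\rho\le\lambda\le(j+4)\rho$.

Apply Lemma \ref{lem-div} with $l=1$ and $r=\rho$. It shows that $\|e^{-\zeta\cdot\zeta}G\|_n$ is bounded in $L^2(S_\lambda)$ for $0\le\lambda\le(j+2)\rho$. By the Paley-Wiener theorem in the variable $\xi_1$,
$$
(1+|t|)^{-n}e^{k\cdot\bx}e^\Delta W\in L^2(\R^4)\qquad\text{for }k=(j+2)\rho d_1 .
$$
This also holds for $|k|\le10\rho$, hence on the convex hull of these vectors. So for a.e.\ $t$, $\hat W(t,\cdot)$ extends holomorphically over a neighbourhood of $[0,(j+1)\rho]d_1$. The extension solves the same differential equation in time and has finite norm $\|\cdot\|_n$, so it equals $G$ off $\Sigma$.

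We may now apply Lemma \ref{lem-div} with either value of $l$ and a small $r$. By \eqref{bestl}, $\|G\|_n$ is bounded in $L^2(S_\lambda)$ for $0\le\lambda\le(j+1)\rho$. Thus $N_{j+1}<\infty$.

By convexity, $G=\hat W$ is now holomorphic over the $10\rho$-neighbourhood of the whole ray $\R_+d_1$. We apply Lemma \ref{lem-div} on $S_{(j+1)\rho}$ with $r=\rho$ and $n=j+3$. For large $j$, its second part applies and $n^2/A\lesssim1$. The discs lie over the ball $B(j\rho d_1,10\rho)$. So \eqref{bestl}, \eqref{Wg} and Plancherel's theorem give
$$
N_{j+1}\le\frac CjN_j,
$$
with $C$ independent of $j$. Hence $N_j$ decays faster than any exponential. If $W\neq0$, however, then $N_j\gtrsim e^{-C'j}$. So $W=0$.

Since $t_*$ is arbitrary, $w$ does not depend on time, and $-\Delta w+w=|w|^{3/2}$. Thus $w=(1-\Delta)^{-1}|w|^{3/2}>0$. Positive $H^1$ solutions of this equation are radial up to a translation \cite{GNN}, and the radial one is unique \cite{Kw}.
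\end{proof}

\section{Monotonicity estimates}\label{sec-mon}

From now on, $u\neq0$ is an energy solution and $\nu$ is admissible. We remove the cleanness assumption from Lemma \ref{lem-clean}, first on time intervals of length $O(R)$ and then on all intervals.

\subsection{Intervals of length $O(R)$}

\begin{proposition}\label{prop-avg}
Let $t_n\ge0$, $z_n\in\R^3$, $R_n\to\infty$, $0\le T_n\lesssim R_n$ and $\sigma_n\to\sigma>0$. Set
$$
\mathcal D_n=H^{R_n}_{\sigma_n}(t_n,\nu\cdot z_n)-H^{R_n}_{\sigma_n}(t_n+T_n,\nu\cdot z_n+\sigma_nT_n).
$$
Then $\liminf\mathcal D_n\ge0$. If $\mathcal D_n\to0$, then for every $\psi\in C_c^\infty(\R^3)$,
\begin{equation}\label{transp}
\int\psi\Big(\frac{\bx-z_n-\sigma_nT_ne_1}{R_n}\Big)u^2(t_n+T_n)-\int\psi\Big(\frac{\bx-z_n}{R_n}\Big)u^2(t_n)\to0 .
\end{equation}
\end{proposition}

Extend $u$ evenly in time, and put $\tau_{t,z}v=v(t+\cdot,z+\cdot)$. Let $\mathcal X$ be the closure of the translates of $u$ in $C(\R;L^2_{loc})$. It is a compact metric space containing $0$. Its elements satisfy the same $H^1$ and local $L^2_tH^2$ bounds as $u$, see \eqref{smooth}. Convergence in $\mathcal X$ therefore implies, locally, weak convergence in $L^2_tH^2$ and strong convergence in $C_tL^4\cap L^2_tW^{1,4}$.

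Let $\mathcal K\subset\mathcal X$ be the closed set of elements which solve the equation for all times. It contains every limit of $\tau_{t_n,z_n}u$ with $t_n\to+\infty$. For a density $g$, such as $\N$ or $\J$, we set $g^\flat(v)=\int_{[0,1]^4}g(v)$.

\begin{lemma}\label{lem-erg}
Let $\mu$ be a Radon measure on $\mathcal K\setminus\{0\}$, invariant under all $\tau_{t,z}$, with $\N^\flat\in L^1(\mu)$. Then $\int D^\flat_{\sigma,\sigma}d\mu\ge0$. If equality holds, then $\mu$ is carried by the translates of $Q_\sigma(\bx-\sigma te_1)$. For any such $\mu$ carried by these translates, $\int(\J-\sigma v^2e_1)^\flat d\mu=0$.
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the finite measure $(v^2)^\flat\mu$, restricted to the Borel sets which are invariant under space translations. For $\Phi\ge0$ write $[\Phi](v)=\int\Phi(\tau_{0,z}v)\,dz$. Since $[(v^2)^\flat]=M(v)$, Fubini's theorem and the invariance of $\mu$ give
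\begin{equation}\label{palm}
\int\Phi\,d\mu=\int\frac{[\Phi]}M\,d\mathbb P .
\end{equation}
Apply this to $\Phi=\Psi\cdot(v^2)^\flat\circ\tau_{t,0}$, with $\Psi$ invariant under space translations. As the mass is conserved, we find that $\mathbb P$ is invariant under time translations.

We have $[g^\flat]=\int_0^1\int_{\R^3}g$. By Birkhoff's theorem, if $|g|\lesssim\N+\mathcal C$, then for a.e.\ $v$ the limit
$$
\langle g\rangle=\lim_{T\to\pm\infty}\frac1T\int_0^T\!\!\int g
\quad\text{exists, and}\quad\int g^\flat d\mu=\int\frac{\langle g\rangle}M\,d\mathbb P .
$$
Together with dominated convergence, the same theorem gives for a.e.\ $v$
\begin{equation}\label{tight}
\lim_{L\to\infty}\ \lim_{T\to\pm\infty}\frac1T\int_0^T\!\!\iint_{|\bx-\bx'|>L}(\N+\mathcal C)(t,\bx)\,v^2(t,\bx')=0 .
\end{equation}
The ergodic mean of a positive function is positive a.e. So Proposition \ref{prop-ineq} gives $\langle K_1\rangle<0$ a.e. Fix $v$ with these properties, and let $V=\langle\J\rangle/M$.

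We claim that \eqref{conc} holds. For $\psi\in C_c^\infty$, write $\psi_T=\psi((\bx-Vt)/T)$. By \eqref{locM},
$$
\Big[\int\psi_Tv^2\Big]_{t=0}^{t=T}=\frac1T\int_0^T\!\!\int(\nabla\psi)_T\cdot(\J-Vv^2)+o(1).
$$
By \eqref{tight}, we may replace $(\nabla\psi)_T$ by its mean $M^{-1}\int(\nabla\psi)_Tv^2$. This mean is a bounded function of $t$, and its derivative is $O(1/|T|)$ by \eqref{locM}. Since $\int_0^t\!\int(\J-Vv^2)=o(t)$, an integration by parts in time shows that the right-hand side tends to $0$. Hence $\int\psi_Tv^2(T)\to M\psi(0)$, which proves the claim.

From \eqref{conc} and \eqref{tight}, we get $\frac1T\int_0^T\int_{|\bx-Vt|>\eps T}(\N+\mathcal C)\to0$ for each $\eps>0$. Use \eqref{locE} with $\phi=\psi_T$, where $\psi$ is a coordinate function near the origin and $\sup|\psi|$ is arbitrarily small. This yields
$$
\langle\K\rangle=V\langle h_0\rangle,\qquad\text{hence}\qquad\langle D_{\sigma,\sigma}\rangle=(\sigma-\nu\cdot V)(\langle h_0\rangle+\kappa\sigma M).
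$$

If $V_1+\sqrt3|V_\perp|>0$, then $v$ is a soliton of some speed $c$, by Theorem \ref{th-liou}. By \eqref{poho}, $\langle D_{\sigma,\sigma}\rangle=\kappa(\sigma-c)^2M$.

Otherwise $\nu\cdot V\le0$ and $V_1\le0$. Since $V_1\langle h_0\rangle=\langle K_1\rangle<0$, we have $\langle h_0\rangle>0$. So $\langle D_{\sigma,\sigma}\rangle>0$. All the assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-avg}]
We may pass to subsequences. Let
$$
\chi_n(t,\bx)=\frac1{R_n}\varphi'\Big(\frac{\nu\cdot(\bx-z_n)-\sigma_n(t-t_n)}{R_n}\Big),\qquad t_n\le t\le t_n+T_n,
$$
and $D=D_{\sigma,\sigma}$. By \eqref{clean} with $d=0$, $\iint\chi_n\N\lesssim1$. So \eqref{dH} gives $\mathcal D_n=\iint\chi_nD+o(1)$.

Let $\mu_n$ be the image of the measure $\chi_n1_{t\le t_n+T_n-1}\,dt\,dz$ under $(t,z)\mapsto\tau_{t,z}u$, restricted to $\mathcal X\setminus\{0\}$. Averaging $\chi_n$ over unit boxes multiplies it by $1+O(1/R_n)$, except on two unit time intervals. On these we use $\int\chi_nD\ge-C/R_n$. Therefore
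\begin{equation}\label{Dn}
\mathcal D_n\ge\int D^\flat d\mu_n-o(1),\qquad\int\N^\flat d\mu_n\lesssim1 .
\end{equation}

Any $\Phi\in C_c(\mathcal X\setminus\{0\})$ is dominated by a multiple of the integral of $v^2$ over a fixed space-time box. Hence $\int|\Phi(\tau_{t,z}u)|\,dz\lesssim1$ uniformly in $t$. So $\mu_n$ converges vaguely to a Radon measure $\mu$, which is carried by $\mathcal K$. A fixed translation changes $\chi_n$ by $O(R_n^{-2})$ outside two bounded time intervals, so $\mu$ is invariant. By lower semicontinuity, $\N^\flat\in L^1(\mu)$.

The function $D^\flat$ is bounded and lower semicontinuous on $\mathcal X$, and $|D^\flat|\lesssim\N^\flat$. Let $s(v)=\sup_{0\le t\le1}\|v(t)\|_{L^2([0,1]^3)}$. By \eqref{cube}, $D^\flat\ge c\N^\flat$ when $s(v)$ is small. Let $\Theta_\eps\in[0,1]$ be a continuous function of $s$, equal to $0$ for $s\le\eps/2$ and to $1$ for $s\ge\eps$. Then \eqref{Dn} gives
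$$
\mathcal D_n\ge\int\Theta_\eps D^\flat d\mu+c\int(1-\Theta_\eps)\N^\flat d\mu_n-o(1).
$$
Letting $\eps\to0$ and using Lemma \ref{lem-erg}, we get $\liminf\mathcal D_n\ge0$.

Suppose now that $\mathcal D_n\to0$. Then $\int D^\flat d\mu=0$, so $\mu$ is carried by solitons of speed $\sigma$. Moreover
\begin{equation}\label{nodust}
\lim_{\eps\to0}\limsup_n\int(1-\Theta_\eps)\N^\flat d\mu_n=0 .
\end{equation}
Let $\vartheta\ge0$ be Lipschitz with compact support, and repeat the construction with
$$
\chi_n'=\frac1{R_n}\vartheta\Big(\frac{\bx-z_n-\sigma_n(t-t_n)e_1}{R_n}\Big)\lesssim\chi_n .
$$
We obtain an invariant measure $\mu'\lesssim\mu$. The functions $\J^\flat$ and $(v^2)^\flat$ are continuous and $O(\N^\flat)$. So by \eqref{nodust} and Lemma \ref{lem-erg},
$$
\iint\chi_n'(\J-\sigma_nu^2e_1)\to\int(\J-\sigma v^2e_1)^\flat d\mu'=0 .
$$
We take for $\vartheta$ the positive and negative parts of the $\partial_i\psi$, and \eqref{transp} follows from \eqref{locM}.
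\end{proof}

\subsection{Arbitrary intervals}

Let $\bar m=\kappa M(u_0)$.

\begin{proposition}\label{prop-long}
Let $0<\eta\le\sigma/2$ and $\delta=\delta([\sigma/2,2\sigma])$. For all large $R$ and all $0\le t_1<t_2$, the following holds. Given one of the numbers $X_1,X_2$, the other can be chosen so that
\begin{equation}\label{long}
|X_2-X_1-\sigma(t_2-t_1)|\le\eta(t_2-t_1),\qquad H^R_\sigma(t_2,X_2)\le H^R_\sigma(t_1,X_1)+\eta\bar m .
\end{equation}
Moreover, there are $\sigma'$ with $|\sigma'-\sigma|\le\eta/2$ and $\eps>0$ such that the slab $|\nu\cdot\bx-\sigma't|\le\eps t/2$ is $\delta$-clean for all large $t$.
\end{proposition}

\begin{proof}
We choose $\eps\le\eta/6$ small, then $L$ large, then $R$ large. Put $\gamma=\eps\bar m$, $T=LR$ and $m=\kappa M^R$, and omit the index $R$. Thus $H_s=H_0+sm$. By Proposition \ref{prop-avg},
\begin{equation}\label{step}
H_s(t+t',X+st')\le H_s(t,X)+\gamma
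\end{equation}
for all $t\ge0$, $X\in\R$, $0\le t'\le T$ and $s\in[\sigma/2,2\sigma]$.

Suppose that $X_1$ is given. We allow $t_2=\infty$, and consider the wedge
$$
\mathcal W=\{(t,X):t_1\le t\le t_2,\ |X-X_1-\sigma(t-t_1)|\le\eta(t-t_1)\}.
$$
Let $\theta=\eta/(4\bar m)$. Choose $(t_*,X_*)\in\mathcal W$ at which $H_\sigma-\theta m^2$ is within $\gamma$ of its infimum over $\mathcal W$. Put
$$
m_*=m(t_*,X_*),\qquad\sigma'=\sigma-2\theta m_*,\qquad H=H_{\sigma'},\qquad H_*=H(t_*,X_*).
$$
Then $|\sigma'-\sigma|\le\eta/2$, and $H_\sigma-\theta m^2=H-\theta(m-m_*)^2+\theta m_*^2$. Hence
\begin{equation}\label{strict}
H\ge H_*-\gamma+\theta(m-m_*)^2\qquad\text{on }\mathcal W .
\end{equation}
Let $\ell(t)=X_*+\sigma'(t-t_*)$. We claim that
\begin{equation}\label{low}
H(t,X)\le H_*+3\gamma\qquad\text{for }t_*\le t\le t_2,\quad|X-\ell(t)|\le\eps(t-t_*).
\end{equation}
For $t\le t_*+T$ this follows from \eqref{step}, even with $2\gamma$ in place of $3\gamma$. Suppose that it holds up to time $t_*+jT$.

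Take $(t,X)$ as in \eqref{low}, with $t\le t_*+jT$ and $t+T\le t_2$. Let $X_\pm=X+(\sigma'\pm3\eps)T$. The points $(t+T,X_\pm)$ lie in $\mathcal W$, and \eqref{step} with $s=\sigma'\pm3\eps$ gives $H\le H_*+7\gamma$ at both. By \eqref{strict},
$$
|m(t+T,X_\pm)-m_*|\le\bar m\sqrt{32\eps/\eta}.
$$
So at time $t+T$, the mass in $X_-\le\nu\cdot\bx\le X_+$ is $O(\sqrt{\eps/\eta})$. This is less than $\delta$ if $\eps$ is small. Letting $(t,X)$ vary, we find that the slab
\begin{equation}\label{slab}
|\nu\cdot\bx-\ell(s)|\le\eps(s-t_*)+\eps T
\end{equation}
is $\delta$-clean for $t_*+T\le s\le\min(t_2,t_*+(j+1)T)$.

Now let $(t,X)$ be as in \eqref{low}, with $t$ in this last range. Consider the path
$$
X(s)=\ell(s)\pm\max\big(0,\ |X-\ell(t)|-2\eps(t-s)\big),\qquad t_*+T\le s\le t,
$$
with the sign such that $X(t)=X$. Its distance to the boundary of \eqref{slab} is at least $\eps T+\eps\min(t-s,s-t_*)$. By Lemma \ref{lem-clean},
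$$
H(t,X)\le H_*+2\gamma+C\eps^{-1}e^{-\eps L}\le H_*+3\gamma
$$
if $L$ is large. This proves \eqref{low} by induction on $j$.

For $t_2<\infty$ take $X_2=\ell(t_2)$. By \eqref{low} and the choice of $(t_*,X_*)$,
$$
H_\sigma(t_2,X_2)\le H_\sigma(t_1,X_1)+4\gamma+\theta\bar m^2,
$$
which gives \eqref{long}. For $t_2=\infty$, the last assertion follows from \eqref{slab}.

If $X_2$ is given, we apply the same argument to the functions $-H_s(-t,-X)$ and $-m(-t,-X)$ on $[-t_2,-t_1]$. They obey the same monotonicity bounds.
\end{proof}

\section{Proof of Theorem \ref{th-res}}\label{sec-th}

Existence was shown in Proposition \ref{prop-ex}. We keep $\nu$ fixed until the last subsection.

\subsection{The asymptotic speeds}

Call $\sigma>0$ \emph{regular} if $\|u(t)\|_{H^1(|\nu\cdot\bx-\sigma t|\le\eps t)}\to0$ for some $\eps>0$.

\begin{lemma}\label{lem-speeds}
For each $\beta>0$, only finitely many speeds $\sigma\ge\beta$ are irregular. For large $\sigma$, $\|u(t)\|_{H^1(\nu\cdot\bx>\sigma t)}\to0$. For regular $\sigma$, the limits
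$$
\mathsf M(\sigma)=\lim_{t\to\infty}\int_{\nu\cdot\bx>\sigma t}u^2,\qquad\mathsf E(\sigma)=\lim_{t\to\infty}\int_{\nu\cdot\bx>\sigma t}h_0
$$
exist, and they are locally constant in $\sigma$.
\end{lemma}

\begin{proof}
The limits exist by Lemma \ref{lem-clean}, applied with $X(t)=\sigma t$ to $H_1^R$ and $H_2^R$.

Let $[\sigma_1,\sigma_2]\subset\Lambda$, and suppose that the slab $\sigma_1t\le\nu\cdot\bx\le\sigma_2t$ is $\delta(\Lambda)$-clean for large $t$. We show that every $\sigma\in(\sigma_1,\sigma_2)$ is regular. Fix a large $R$ and let $H=H^R_{\sigma_1}$. By Lemma \ref{lem-clean}, $H(t,\sigma t)$ has a limit $\bar H(\sigma)$. Let $\sigma<\sigma'$ be in $(\sigma_1,\sigma_2)$. The line of slope $\sigma_1$ issued from $(t,\sigma't)$ later meets the line $X=\sigma t$. Lemma \ref{lem-clean} along it gives $\bar H(\sigma)\le\bar H(\sigma')$. On the other hand, \eqref{cube} gives
$$
H(t,\sigma t)-H(t,\sigma't)\ge c\|u(t)\|^2_{H^1(\sigma t<\nu\cdot\bx<\sigma't)}-o(1).
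$$
So this norm tends to zero.

By the last assertion of Proposition \ref{prop-long}, regular speeds are therefore dense. Moreover, if $\sigma_1<\sigma_2$ are regular and $\mathsf M(\sigma_1)-\mathsf M(\sigma_2)<\delta(\Lambda)$, then all the speeds between them are regular. So the monotone function $\mathsf M$ jumps by at least $\delta(\Lambda)$ at each irregular speed interior to $\Lambda$, and these speeds are finite in number.

It remains to treat large speeds. By \eqref{locM}, $\limsup\int_{\nu\cdot\bx>\sigma t}u^2\lesssim1/\sigma$. So for some $\sigma\ge1$, the half-space $\nu\cdot\bx>\sigma t$ is $\delta(\{1\})$-clean for $t\ge t_0$. Use Lemma \ref{lem-clean} on $[t_0,t]$ with $X(s)=2\sigma t-(t-s)$. Since $X(t_0)\to\infty$, we get $\limsup H^R_1(t,2\sigma t)\le0$. By \eqref{cube}, $\|u(t)\|_{H^1(\nu\cdot\bx>2\sigma t)}\to0$.
\end{proof}

\subsection{The part of the solution moving at a given speed}

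Let $c$ be irregular. Denote by $\mathsf M_\pm$, $\mathsf E_\pm$ the values of $\mathsf M$, $\mathsf E$ just above and just below $c$, and set $\mathsf H_\pm=\mathsf E_\pm+\kappa c\mathsf M_\pm$.

\begin{lemma}\label{lem-limit}
We have $\mathsf H_+=\mathsf H_-$. If $t_n\to\infty$, $\nu\cdot z_n/t_n\to c$ and $\tau_{t_n,z_n}u\to v\ne0$ in $\mathcal X$, then $v$ is a soliton of speed $c$.
\end{lemma}

\begin{proof}
Let $t_n\to\infty$, $X_n/t_n\to c$, $R_n\to\infty$ and $R_n=o(t_n)$. Fix a small $\eta$. Apply \eqref{long} with $\sigma=c\pm2\eta$, on $[t_n,2t_n]$, with $X_1=X_n$. The ratio $X_2/t_2$ stays in a compact set of regular speeds on the side $\pm$ of $c$. Hence
$$
\liminf H^{R_n}_c(t_n,X_n)\ge\mathsf H_\pm-C\eta .
$$
Apply it next on $[t_n/2,t_n]$ with $X_2=X_n$. Now $X_1/t_1$ lies on the side $\mp$, and we obtain $\limsup H^{R_n}_c(t_n,X_n)\le\mathsf H_\mp+C\eta$. Therefore
\begin{equation}\label{flat}
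\lim H^{R_n}_c(t_n,X_n)=\mathsf H_+=\mathsf H_- .
\end{equation}

Let $v$ be as in the statement, and $T_j\to\infty$. Choose $n=n_j$ so large that $T_j=o(t_n)$, and that $\tau_{t_n,z_n}u-v\to0$ in $L^2(|\bx|\le T_j^2)$ uniformly for $|t|\le T_j$. By \eqref{flat}, the second part of Proposition \ref{prop-avg} applies with $R=T_j$ and $\sigma=c$, on both $[t_n-T_j,t_n]$ and $[t_n,t_n+T_j]$. It gives
$$
\int\psi\Big(\frac{\bx\mp cT_je_1}{T_j}\Big)v^2(\pm T_j)\to M(v)\psi(0).
$$
Thus $v$ satisfies \eqref{conc} with $V=ce_1$, and Theorem \ref{th-liou} applies.
\end{proof}

Let $u_c=\vartheta(\nu\cdot\bx/t)u$. Here $\vartheta\in C_c^\infty(0,\infty)$ equals $1$ near $c$, and its support contains no other irregular speed. Then
$$
M(u_c)\to\mathsf M_--\mathsf M_+,\qquad\int h_c(u_c)\to\mathsf H_--\mathsf H_+=0 .
$$

Take any $t_n\to\infty$. We use the profile decomposition for bounded sequences in $H^1$, see \cite{HmK}. Along a subsequence, $u_c(t_n)$ is a sum of weak limits of its translates, placed at mutually diverging points, and of a remainder $r_n$. The remainder becomes arbitrarily small in $L^{5/2}$ as the number of profiles grows, and the mass and the energy decouple.

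By Lemma \ref{lem-limit}, each nonzero profile is a translate of $Q_c$. So their number $N$ is finite, and $r_n\to0$ in $L^{5/2}$. Since $\int h_c(Q_c)=0$ by \eqref{poho}, we obtain
$$
\frac12\|\nabla r_n\|_{L^2}^2+\kappa c\|r_n\|_{L^2}^2\to0 .
$$
In particular $N=(\mathsf M_--\mathsf M_+)/M(Q_c)$ does not depend on the sequence. Hence there are points $z_1(t),\dots,z_N(t)$ with diverging mutual distances such that
\begin{equation}\label{cluster}
\Big\|u_c(t)-\sum_{i=1}^NQ_c(\cdot-z_i(t))\Big\|_{H^1}\to0 .
\end{equation}

By Lemma \ref{lem-limit} again, $\tau_{n,z_i(n)}u\to Q_c(\bx-cte_1)$ as the integer $n$ tends to infinity. So, up to their order and to $o(1)$, the centers at time $n+s$ are the points $z_i(n)+cse_1$, uniformly for $0\le s\le1$. We relabel the centers so that $z_i(n+1)-z_i(n)\to ce_1$, and interpolate. This gives $C^1$ curves with $z_i'\to ce_1$ for which \eqref{cluster} still holds.

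\subsection{Conclusion}

List the irregular speeds in decreasing order, each repeated $N$ times. Lemma \ref{lem-speeds} and \eqref{cluster} give the convergence \eqref{res} in the half-space $\nu\cdot\bx>\beta t$, for every $\beta>0$.

The sums obtained for $\nu$ and for $e_1$ are both concentrated near the positive $x$-axis, where the two half-spaces overlap. So they differ by $o(1)$ in $H^1$, and the speeds and curves found for $e_1$ work for every $\nu$. If $\theta<\sqrt3$, the region $x+\theta|y|>\beta t$ is covered by finitely many half-spaces $\nu\cdot\bx>\beta t$ with $\nu$ admissible. This proves \eqref{res}. The bound on $\sum M(Q_{c_j})$ follows from the conservation of mass.

Finally, let $\sigma$ be regular and $\eta$ small. Apply \eqref{long} with $t_1=0$, and let successively $t_2\to\infty$, $X_1\to-\infty$ and $\eta\to0$. We obtain
$$
\sum_{c_j>\sigma}\big(E(Q_{c_j})+\kappa\sigma M(Q_{c_j})\big)\le E(u_0)+\kappa\sigma M(u_0).
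$$
Letting $\sigma\to0$ gives $\sum_jE(Q_{c_j})\le E(u_0)$. \qed

\end{document}
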